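# The Weyl remainder of ellipsoids with distinct axes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an ellipsoid in $\mathbb R^d$ with distinct axes, $d\ge55$, the number of Dirichlet eigenvalues up to $\lambda^2$ is shown to differ from Weyl's two main terms by $O(\lambda^{d-2+\varepsilon})$. The exponent $d-2$ is best possible. A power saving is obtained in every dimension. The proof rests on a lattice point estimate for curved hypersurfaces and on an analysis of the action variables which is uniform up to their singularities.

## 1. Introduction

Let $\mathcal E\subset\mathbb R^d$ be a bounded domain with smooth boundary and Dirichlet eigenvalues $\lambda_n^2$, and put $N(\lambda)=\#\{n:\lambda_n\le\lambda\}$. Its *Weyl remainder* is
$$\mathcal R(\lambda):=N(\lambda)-\frac{v_d\operatorname{vol}(\mathcal E)}{(2\pi)^d}\lambda^d+\frac{v_{d-1}\operatorname{vol}(\partial\mathcal E)}{4(2\pi)^{d-1}}\lambda^{d-1},\tag{1.1}$$
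where $v_d$ is the volume of the unit ball. Ivrii [12] and Melrose [17] proved $\mathcal R(\lambda)=o(\lambda^{d-1})$ under hypotheses on the billiard flow. This bound holds for all convex analytic domains; see Safarov and Vassiliev [19]. Sharper estimates under quantitative hypotheses on the flow are surveyed in [13].

The true order of $\mathcal R(\lambda)$ has mainly been studied when the variables separate, which leads to a lattice point problem (cf. Colin de Verdière [3]). For the disc, the bound $O(\lambda^{2/3})$ is due to Kuznecov and Fedosov [15] and to Colin de Verdière [4]. Kuznecov [14] extended it to ellipses. For the ball in $\mathbb R^d$ it is known that
$$\mathcal R(\lambda)\ll\lambda^{d-2+131/208+\varepsilon},\qquad \mathcal R(\lambda)=\Omega(\lambda^{d-3/2}).$$
See Guo [10], the refinement in [11], and Eswarathasan, Polterovich and Toth [7]. Closing this gap is a planar problem, comparable to the circle problem. To our knowledge, the exact exponent has not been determined for any smooth domain in dimension $d\ge2$.

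An ellipsoid with distinct axes leads to a genuinely $d$-dimensional problem, which we solve for large $d$.

**Theorem 1.** *Let $\mathcal E\subset\mathbb R^d$ be an ellipsoid whose axes have pairwise distinct lengths. If $d\ge55$, then for every $\varepsilon>0$,*
$$\mathcal R(\lambda)=O(\lambda^{d-2+\varepsilon}),\qquad\mathcal R(\lambda)=\Omega(\lambda^{d-2}).$$
*For every $d\ge2$, $\mathcal R(\lambda)=O(\lambda^{d-1-1/90})$.*

**Remarks.** The lower bound is classical. If $\mathcal R(\lambda)=o(\lambda^{d-2})$, the third coefficient of the heat trace would vanish, whereas it is a nonzero multiple of the total mean curvature of $\partial\mathcal E$ [16].

For $d<55$ we do not determine the exponent, and for $d=2$ the bound of [14] is better than ours. The numbers $55$ and $1/90$ have not been optimized.

Implied constants may depend on $\mathcal E$ and $\varepsilon$, and $c$ denotes small positive constants. We write $e(x)=e^{2\pi ix}$, and $\|P\|$ for the maximum modulus of the coefficients of a polynomial.

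## 2. Auxiliary results

**Lemma 1.** *Let $\chi$ be an even real Schwartz function whose Fourier transform equals $1$ near $0$ and has sufficiently small support. Put $\Psi(s)=\mathbf 1_{s\le0}-\int_s^\infty\chi$. Then*
$$\mathcal R(\lambda)=\sum_n\Psi(\lambda_n-\lambda)+O(\lambda^{d-2}\log\lambda).\tag{2.1}$$

**Proof.** The sum equals $N-\chi*N$. By Ivrii [12], $\chi*dN$ has an asymptotic expansion in the powers $\lambda^{d-1},\lambda^{d-2},\dots$, whose first two terms correspond to those in (1.1). ∎

Note that $\Psi$ has bounded variation and decays rapidly. Next, let $z_0>z_1>\dots$ be the zeros of the Airy function, and
$$t_k:=\tfrac2{3\pi}|z_k|^{3/2}=k+\tfrac34+O((k+1)^{-1}).$$

**Lemma 2.** (A simple turning point.) *Let $a(x)$ be holomorphic and bounded for $|x|<2$, and real with $a\gg1$ on $[-1,1]$. For large $\kappa$, let $E\ne0$ be a real solution of $E''+\kappa^2xa(x)E=0$ with $E(-1)E'(-1)\ge0$. Then its zeros $x_0<x_1<\dots$ in $(-1,1]$ satisfy*
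$$\Big(\frac1\pi\int_0^{x_k}\sqrt{xa(x)}\,dx\Big)^{2/3}=\Big(\frac{t_k}\kappa\Big)^{2/3}+O(\kappa^{-2}).$$

**Proof.** This follows from the uniform Airy expansion with two terms; see Olver [18, Ch. 11, §7]. The second term shifts the Langer variable by $O(\kappa^{-2})$. The condition at $-1$ makes the admixture of the other solution exponentially small. ∎

For a unimodular lattice $\Gamma\subset\mathbb R^{14}$, let $\alpha_j(\Gamma)$ be the reciprocal of the least covolume of a sublattice of rank $j$. Put $\alpha_0=1$ and $\alpha=\max_j\alpha_j$.

**Lemma 3. (A)** *The ball of radius $s\ge1$ about $0$ contains $O(s^{14}\alpha(\Gamma))$ points of $\Gamma$.*

**(B)** *If the sublattice $\Delta$ realizes $\alpha_j(\Gamma)$, $0<j<14$, and $g\in SL_{14}(\mathbb R)$, $\|g^{\pm1}\|\le M$, then*
$$\alpha_j(g\Gamma)\le\operatorname{covol}(g\Delta)^{-1}+M^{28}\max_{i\ge1}\sqrt{\alpha_{j-i}(\Gamma)\alpha_{j+i}(\Gamma)}.$$

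**Proof.** See Eskin, Margulis and Mozes [6, §§3, 5]. For (B), suppose that $g\Delta'\neq g\Delta$ realizes $\alpha_j(g\Gamma)$, and use
$$\operatorname{covol}(\Delta\cap\Delta')\operatorname{covol}(\Delta+\Delta')\le\operatorname{covol}(\Delta)\operatorname{covol}(\Delta').\qquad∎$$

## 3. Reduction to a lattice point problem

Write $\mathcal E=\{\sum x_j^2/(b-a_j)<1\}$ with $a_1<\dots<a_d<b=:a_{d+1}$, and put
$$A(u)=\prod_{j\le d}(u-a_j),\qquad J_j=(a_j,a_{j+1}).$$
The roots $u_j\in J_j$ of $\sum x_l^2/(u-a_l)=1$ are coordinates on the positive orthant of $\mathcal E$. With $ds_j=du_j/(2\sqrt{|A(u_j)|})$, the Laplacian is $\sum_j\prod_{l\ne j}|u_j-u_l|^{-1}\partial_{s_j}^2$. The eigenvalue problem therefore separates into
$$E_j''(s_j)+(-1)^{d-j}P(u_j)E_j(s_j)=0\qquad(j=1,\dots,d),\tag{3.1}$$
where $P$ is a real polynomial of degree $d-1$ whose leading coefficient is the eigenvalue. At $b$ there is a Dirichlet condition. At $a_l$, $l\le d$, there is a Dirichlet or Neumann condition according to the parity in $x_l$.

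We use Klein's oscillation theorem and the expansion theorem for this multiparameter problem; see Volkmer [20, Chs. 3, 6]. For each of the $2^d$ parity classes and each $n\in\mathbb Z_{\ge0}^d$, there is exactly one polynomial for which $E_j$ has $n_j$ interior zeros for all $j$. The resulting products $\prod E_j$ form an orthogonal basis of eigenfunctions. We fix a parity class and denote this polynomial by $\lambda^2P_n$ and its leading coefficient by $\lambda_n^2$.

Let $\mathcal P$ be the open cone of real polynomials $P$ of degree at most $d-1$ for which $P/A$ is positive somewhere on each $J_j$. By (3.1), $P_n\in\mathcal P$. Counting sign changes shows that every $P\in\mathcal P$ has the form
$$P(u)=\Lambda^2\prod_{i<d}(u-\gamma_i),\qquad \Lambda>0,\quad\gamma_1<\dots<\gamma_{d-1},\quad a_i<\gamma_i<a_{i+2}.$$
The *band* $B_j=\{u\in J_j:P/A>0\}$ is an interval. The *gap* between $B_i$ and $B_{i+1}$ has endpoints $\gamma_i$ and $a_{i+1}$. We call $P$ *regular* if all $\gamma_i-a_{i+1}\ne0$. The signs of these differences define its *chamber*. Put
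$$I_j(P)=\frac1{2\pi}\int_{B_j}\sqrt{P/A}\,du,\qquad K(P)=(I_1,\dots,I_{d-1},I_d^{2/3}).$$
Since some $J_j$ contains no root, $\sum I_j\asymp\Lambda$.

Let $\delta_i$ be the distance from $\gamma_i$ to the other zeros of $AP$, and $\rho=\min_i\delta_i|P'(\gamma_i)|$. We put $\rho=0$ if $P$ is not regular. Considering the root nearest to $z\in\mathbb C$, we see that
$$|P(z)|\gg\rho\qquad\text{if }|z-\gamma_i|\gg\delta_i\text{ for all }i.\tag{3.2}$$
By Rouché's theorem, a perturbation of $P$ of norm $c\rho$ thus moves each $\gamma_i$ by a small fraction of $\delta_i$. Finally, let
$$y(n,\sigma)=\Big(\frac{n_1+\sigma_1}\lambda,\dots,\frac{n_{d-1}+\sigma_{d-1}}\lambda,\Big(\frac{t_{n_d}+\sigma_d}\lambda\Big)^{2/3}\Big).$$

**Proposition 1.** *We have $\lambda_n\asymp1+|n|$. For $\lambda_n\asymp\lambda$,*
$$K(P_n)=y(n,0)+O(\lambda^{-1}\log\lambda).\tag{3.3}$$
*If moreover $\rho=\rho(P_n)\ge\lambda^{-1}\log\lambda$, then*
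$$K(P_n)=y(n,\sigma)+O(\lambda^{-2}\rho^{-1}\log\lambda),\tag{3.4}$$
*where $\sigma$ depends only on the parity class and the chamber, and $\sigma_d=0$ if $\gamma_{d-1}>a_d$.*

**Proof.** Write $P=P_n$, and (3.1) as $E''+\lambda^2VE=0$. Where $V>0$, the Prüfer angle defined by $\cot\phi=E'/(\lambda\sqrt VE)$ satisfies
$$\phi'=\lambda\sqrt V\,(1+\beta\sin2\phi),\qquad\beta=\frac{V'}{4\lambda V^{3/2}}.$$
Both $V$ and $\beta$ have $O(1)$ intervals of monotonicity. By Sturm's theorem, $E$ has $O(1)$ zeros where $\lambda^2V\le1$. On the remaining set, $\log V$ has variation $O(\log\lambda)$. Hence $\lambda I_j=n_j+O(\log\lambda)$. Taking $\lambda=\lambda_n$ gives the first assertion.

If $b-\gamma_{d-1}\le c$, Lemma 2 applies to the $d$-th equation up to the endpoint $b$, with $\kappa\asymp\lambda$. It gives the last components of (3.3) and (3.4) with error $O(\lambda^{-2})$. Otherwise $I_d\asymp1$. Thus (3.3) holds in either case. For the remaining equations it suffices to show that
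$$\lambda I_j=n_j+\text{const}+O((\lambda\rho)^{-1}\log\lambda).$$

Let $\gamma_i$ be an endpoint of $B_j$. Since $EE'$ vanishes at the far end of the adjacent gap and is monotone on it, Lemma 2 applies to a neighbourhood $|u-\gamma_i|\le c\delta_i$, with
$$\kappa\asymp\lambda\big(\delta_i^3|P'(\gamma_i)/A(\gamma_i)|\big)^{1/2}\gg\lambda\rho.$$
Here we used $|AP'|(\gamma_i)\ll\delta_i$. At a zero of $E$ at distance $\asymp\delta_i$ from $\gamma_i$, the angle is therefore $\pi/4+\lambda\int\sqrt V+O((\lambda\rho)^{-1})$, counted from the turning point. We cut the band at this zero.

On what remains, let $\delta$ be the distance from $u$ to the nearest root. Then $|P'/P|\ll1/\delta$ and $|AP|\ll\delta^2$, so (3.2) gives $\beta\ll(\lambda\rho)^{-1}$. Consequently
$$\lambda\int\sqrt V\,ds=\int\big(1-\beta\sin2\phi+O(\beta^2)\big)\,d\phi=\int d\phi+O\Big(\frac{\log\lambda}{\lambda\rho}\Big),$$
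by partial integration and $\int\beta^2d\phi\ll\sup|\beta|\int|V'/V|$. At an endpoint $a_l$, the boundary condition prescribes $\phi$ modulo $\pi$. This proves (3.4). ∎

## 4. Analysis of the action variables

The next proof describes the frequencies $\omega_j$ by a conformal map. For the connection of ellipsoidal billiards with potential theory on several intervals, compare Dragović and Radnović [5].

**Proposition 2. (A)** *At a regular $P$ the derivative $DI$ is invertible. If $\Lambda=1$, the numbers $\omega_j=\partial\Lambda/\partial I_j$ satisfy*
$$\omega_j\asymp1\quad(j<d),\qquad\omega_d\asymp(b-\gamma_{d-1})^{-1/2}.$$
*The Hessian of $\Lambda$ with respect to $I$ takes on $\sum\xi_i\,\partial I/\partial\gamma_i$ the value $-\sum h_i\xi_i^2$, where $|h_i|\gg\delta_i$.*

**(B)** *$K$ is a homeomorphism of $\mathcal P$ onto $(0,\infty)^d$, and $K^{-1}$ is Lipschitz where $\Lambda\asymp1$. The non-regular polynomials have an image of measure zero.*

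**Proof.** If $DI_l$ annihilates a polynomial, that polynomial has a zero in $B_l$. Hence $DI$ is invertible, and the inverse image of the $j$-th unit vector is
$$2\omega_j\prod_{l\ne j}(u-c_{jl}),\qquad c_{jl}\in B_l.\tag{4.1}$$
Comparing signs on $B_j$ shows $\omega_j>0$. By homogeneity $\omega\cdot I=1$, so
$$G(z)=\frac1{2\pi}\sum_j\omega_j\int_{B_j}\frac{\sqrt{P/A}}{z-u}\,du$$
is the Cauchy transform of a probability measure. Also $G(\gamma_i)=2\omega\cdot\partial I/\partial\gamma_i=0$.

In the upper half-plane put $\Phi=G\sqrt{A/P}$, with the branch that is positive on the bands. Then $\Phi$ is imaginary on the gaps and on $(-\infty,a_1)$, it is real on $(b,\infty)$, and $\operatorname{Im}\Phi=-\omega_j/2$ on $B_j$. Near an endpoint of $B_j$ other than $b$,
$$\Phi=-\tfrac i2\omega_j+G_0\sqrt{A/P},\tag{4.2}$$
with $G_0$ holomorphic, and $G_0$ vanishes at the endpoint if this is a $\gamma_i$. By reflection, $\Phi'\sqrt{AP}$ is rational, with only a simple pole at $b$ in the finite plane. Since $\Phi\sim z^{-1/2}$ at infinity,
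$$\Phi'(z)=\frac{q(z)}{2(b-z)\sqrt{A(z)P(z)}},\qquad q\text{ monic of degree }d-1.\tag{4.3}$$

For $j<d$, $\Phi$ has equal values at the two ends of $B_j$. Thus $q$ has exactly one zero $c_j$ in each of these bands. It follows from (4.3) that $-\operatorname{Im}\Phi$ is nondecreasing on $(-\infty,b)$. In particular
$$\omega_d\ge\dots\ge\omega_1=2\int_{-\infty}^{a_1}|\Phi'|\gg1.$$
The residue at $b$ gives $\omega_d=\pi q(b)/\sqrt{A(b)P(b)}$, which is of the asserted order. This also bounds the other $\omega_j$, unless $\gamma_{d-1}$ is close to $b$. In that case $\omega_{d-1}\le2|\Phi(\frac12(a_d+b))|\ll1$.

The Hessian in question has entries $-\omega\cdot\partial^2I/\partial\gamma_i\partial\gamma_l$. For $i\ne l$, partial fractions show that the entry is a multiple of $G(\gamma_i)-G(\gamma_l)=0$. For $i=l$, we write the integral near $\gamma_i$ as a loop integral, differentiate, and compare (4.2) with (4.3). This yields
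$$h_i=\tfrac14G_0'(\gamma_i)=\frac{q(\gamma_i)}{4(b-\gamma_i)A(\gamma_i)}.$$
Because $c_l\in J_l$, we get $|h_i|\gg1$ if $\gamma_i\in J_d$, and $|h_i|\gg|\gamma_i-c_j|$ if $\gamma_i\in J_j$, $j<d$. Now $c_j$ is the barycentre of $B_j$ for the density $|\Phi'(u)/(u-c_j)|$. Within $\delta_i/2$ of $\gamma_i$, this density is comparable to a multiple of $|u-\gamma_i|^{-1/2}$. Hence $|\gamma_i-c_j|\gg\delta_i$, which proves (A).

If $I(P)=I(\tilde P)$, then $P-\tilde P$ vanishes somewhere in every $J_j$, so $P=\tilde P$. The map $I:\mathcal P\to(0,\infty)^d$ is continuous, and it is proper since $\sum I_j\asymp\Lambda$. By invariance of domain it is a homeomorphism.

As $I_d\asymp(b-\gamma_{d-1})^{3/2}$, part (A) and (4.1) give $\|(DK)^{-1}\|\ll1$ at regular points with $\Lambda\asymp1$. The other points form finitely many manifolds of lower dimension, on each of which $K$ is smooth. By Sard's theorem, almost every line meets their images in a countable set. The Lipschitz property follows. ∎

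For regular $P$, with the convention $\gamma_0=a_1$, $\gamma_d=b$, we define
$$g_i=|\gamma_i-a_{i+1}|,\qquad s_i^\pm=g_i+|\gamma_{i\pm1}-a_{i+1}|,\qquad T_i=\frac{\log(2+1/g_i)}{\sqrt{s_i^-s_i^+}},$$
$$T=\max_iT_i,\qquad r=\rho/T,\qquad d\nu=\prod_iT_i\prod_{i<l}(\gamma_l-\gamma_i)\,d\gamma,$$
where $1\le i,l<d$. Otherwise we put $r=0$. For $\Lambda\asymp1$ we have $\rho\ll g_is_i^-s_i^+$ for each $i$, whence
$$T\sqrt r\ll1.\tag{4.4}$$

Let $\mathcal G$ be a set of indices with $\delta_i\gg\eta$ for $i\in\mathcal G$. For $\zeta\in\mathbb C^{\mathcal G}$, let $P_\zeta$ arise from $P$ by replacing these $\gamma_i$ with $\gamma_i+\zeta_i$. Let $Z_P$ be the derivative of $\zeta\mapsto K(P_\zeta)$ at $0$.

**Proposition 3.** *Let $P$ be regular, with $\Lambda\asymp1$.*

**(A)** *$K(P_\zeta+g)$ extends to a bounded holomorphic function for $|\zeta|\le c\eta$, $\|g\|\le c\rho$, whose derivative in $g$ is $O(T)$. Moreover $|\det DK(P)|\ll\prod T_i$.*

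**(B)** *For complex $\zeta,v$ with $|\zeta|\le c\eta\sqrt r$ and $|v|\le c^2r$, the equation*
$$K(P_\zeta+g)=K(P)+Z_P\zeta+v$$
*has a holomorphic solution $g=g(\zeta,v)=O(c^2r)$.*

**Proof.** For $i<d$, the sum $I_1+\dots+I_i$ is a constant multiple of $\oint\sqrt{P/A}$, taken over the rectangle of height $2$ whose vertical sides pass through $a_1-1$ and the midpoint of the $i$-th gap. On this contour $(P_\zeta+g)/P$ is close to $1$, by (3.2). On its right side,
$$|AP|\gg(g_i+|\operatorname{Im}z|)^2s_i^-s_i^+.$$
Hence the sum is holomorphic and bounded, with $g$-derivative $O(T_i)$.

If $b-\gamma_{d-1}\ge c$, the rectangle through $b$ shows the same for $i=d$, with derivative $O(1)$, and $I_d\asymp1$. Otherwise $I_d^{2/3}$ is $b-\gamma_{d-1}$ times a nonvanishing holomorphic function, again with derivative $O(1)$. Hadamard's inequality completes (A).

In the range of (B), and for $\|g\|\le cr$, Cauchy's estimates and (4.4) show that the $g$-derivative equals $DK(P)+O(c)$. They also give $K(P_\zeta)=K(P)+Z_P\zeta+O(c^2r)$. Since $(DK)^{-1}$ is bounded, the contraction principle applies. ∎

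If the data are real and the right side in (B) has positive last coordinate, then $P_\zeta+g\in\mathcal P$. Thus (B) describes $K^{-1}$.

**Lemma 4.** *Let $\Lambda=1$. Then $\int r^{-1+\varepsilon}d\nu<\infty$ and $\nu\{b-\gamma_{d-1}\le t\}\ll t$. If $d\ge55$ and $\eta$ is the eighth largest of the $\delta_i$, then also*
$$\int\eta^{-18}r^{-1+\varepsilon}\,d\nu<\infty.$$

**Proof.** Let $\delta_l^*$ be the distance from $\gamma_l$ to $\{a_1,\dots,a_d\}$, with $\delta_0^*=\delta_d^*=1$. Put $\mathcal L=\log(2+1/\min\delta_l)$. For $1\le l\le d-2$ we have $s_l^++s_{l+1}^-\gg1$, hence
$$s_l^+s_{l+1}^-\gg\min(s_l^+,s_{l+1}^-)\ge\max(\gamma_{l+1}-\gamma_l,\ \delta_l^*,\ \delta_{l+1}^*).$$
Thus the density of $\nu$ is $O(\prod\log(2+1/g_i))$, which gives the second assertion.

The Vandermonde product divided by $|P'(\gamma_i)|$ is $\ll\prod_{l\ne i-1,i}(\gamma_{l+1}-\gamma_l)$. Since $T\ll\prod T_l$ and $r\ll\min\delta_l$, we obtain
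$$r^{-1+\varepsilon}\frac{d\nu}{d\gamma}\ll r^\varepsilon\mathcal L^{2d}\sum_i\frac1{\delta_i\delta_{i-1}^*\delta_{i+1}^*}\ll\sum_i(\delta_i\delta_{i-1}^*\delta_{i+1}^*)^{-1+\varepsilon/4}.$$
Each term is integrable.

For $d\ge55$ there are at least $26$ indices $l\ne i$ with $l\equiv i\pmod 2$. At least $19$ of them have $\delta_l\le\eta$. So $\eta^{-18}$ is bounded by a finite sum of products of $19$ factors $\delta_l^{-18/19}$ with distinct such $l$. Since $\delta_l$ depends only on $\gamma_l$ and $\gamma_{l\pm1}$, we may integrate first over the $\gamma_l$ with $l\equiv i\pmod2$. ∎

## 5. Lattice points close to a curved hypersurface

The numbers $h_i$ may have either sign, so we need a lattice point estimate that does not assume convexity. It must also reach the exponent which Götze [8] obtained for positive quadratic forms; the general bounds of Hlawka's type, including Guo's [9], fall short of it.

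As in [8], we bound theta sums by lattice characteristics. These are averaged by the method of Eskin, Margulis and Mozes [6], which Buterus, Götze, Hille and Margulis [2] applied to theta sums; see also Bentkus and Götze [1]. Here the average extends over the tangent plane as well as the frequency.

Let $Q(p)$ be a symmetric $6\times6$ matrix, Lipschitz in $p$ on a fixed cube $\mathcal D\subset\mathbb R^6$, with $Q$ and $Q^{-1}$ bounded. For $0<\tau\ll1$, $X\ge1$ and $Y=X/\tau$, let $\Gamma_X(p,t)$ be the lattice of all vectors
$$(x,x_0,y,y_0)=\big(u/Y,\ X^2(u_0-p\cdot u),\ Y(m+m_0p+tQ(p)u),\ m_0/X^2\big)$$
with $u,m\in\mathbb Z^6$ and $u_0,m_0\in\mathbb Z$.

**Lemma 5.** $\displaystyle\int_{\mathcal D}\int_{|t|\asymp\tau}\alpha(\Gamma_X(p,t))^{1/2}\,dt\,dp\ll\tau X^\varepsilon.$

**Proof.** For an integer $L\ge2$, consider the symplectic maps
$$D(x,x_0,y,y_0)=(x/L,\ L^2x_0,\ Ly,\ y_0/L^2),$$
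$$U_{\xi,s}(x,x_0,y,y_0)=(x,\ x_0-\xi\cdot x,\ y+y_0\xi+sQx,\ y_0).$$
Let $v$ be the unit Plücker vector of a subspace $V$. We claim that, over any fixed box,
$$\iint|DU_{\xi,s}v|^{-1/2}\,d\xi\,ds\ll\log L.\tag{5.1}$$
By symplectic duality we may assume $j=\dim V\le7$. By compactness, an estimate uniform near each $(V,Q)$ suffices.

The integrand is $O(L^4)$. The coordinates of $U_{\xi,s}v$ have degree at most $2$ in $\xi$. Every polynomial $w$ of degree at most $2$ and norm $\gg1$ satisfies
$$\int\min(|w(\xi)|^{-1/2},L^4)\,d\xi\ll\log L.\tag{5.2}$$
Put $\mathcal Y=\{x=0,\ x_0=0\}$.

*Case 1: $V\not\subset\mathcal Y$.* Let $w(\xi)\in\bigwedge^{j-1}\mathbb R^{12}$ be the component of $U_{\xi,0}v$ which involves $x_0$ but not $y_0$. It vanishes only if $(0,0,-\xi,1)\in V$, or if $x_0=\xi\cdot x$ on $V$. Both conditions are affine in $\xi$, and neither holds identically. So $w\ne0$, and this persists uniformly near $V$.

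After the substitution $y=Qy'$, the map $(x,y)\mapsto(x/L,L(y+sQx))$ belongs to the sum of six standard representations of $SL_2$. Its exterior algebra decomposes into spaces of binary forms of degree at most $6$. Take the largest component of $w(\xi)$ and factor it over $\mathbb C$. For a unit vector $(x,y')\in\mathbb C^2$,
$$\int\big(|x|/L+L|y'+sx|\big)^{-3}ds\ll L.$$
Hölder's inequality and the factor $L^2$ from $x_0$ now bound the $s$-integral in (5.1) by $O(|w(\xi)|^{-1/2})$. Apply (5.2).

*Case 2: $V\subset\mathcal Y$.* If $j\le6$, the component of $U_{\xi,s}v$ involving only $y$ is a nonzero affine function of $\xi$, independent of $s$. If $j=7$, the component involving $y$ and $y_0$ is a nonzero constant. In either event $D$ expands this component. Hence (5.2) applies for each $s$, also to nearby subspaces. This proves (5.1).

Put $f=\sum_j\kappa^{j(14-j)}\alpha_j^{1/2}$. The exponents are strictly concave in $j$. So if $\kappa=\kappa(L)>0$ is small enough, Lemma 3(B) and (5.1) give
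$$\iint f(DU_{\xi,s}\Gamma)\,d\xi\,ds\ll f(\Gamma)\log L.$$
By direct calculation, $\Gamma_{LX}(p+\tau X^{-3}\xi,\ t+Y^{-2}s)$ differs from $DU_{\xi,s}\Gamma_X(p,t)$ by a shear of size $O(L^2/X)$. Likewise, $f(\Gamma_X)$ varies by a bounded factor on a box with sides $\asymp\tau X^{-3}$ and $\asymp Y^{-2}$.

Tiling the domain with such boxes, we see that for $X\ge L^2$ the step $X\mapsto LX$ multiplies $\iint f(\Gamma_X)$ by at most $C\log L$, with $C$ independent of $L$. Finally, the nonzero vectors of $\Gamma_1(p,t)$ have length $\gg1$, because $|t|\asymp\tau$. Choosing $L$ large in terms of $\varepsilon$ completes the proof. ∎

From now on, $(k,\theta)$ stands for $(6,1)$ or $(1,\frac13)$.

**Theorem 2.** *Let $F,w$ be smooth real functions on a fixed ball in $\mathbb R^{k+1}$. Suppose that $w$ is supported in a fixed compact subset of it, that $|\partial_{k+1}F|\gg1$, and that the level sets of $F$ have Gaussian curvature $\gg1$ in modulus. Let $R\ge2$, $M\gg1$ and $s_n=RF(n/R)+O(R^{-1+\varepsilon})$. Then*
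$$\sum_{n\in\mathbb Z^{k+1}}w(n/R)\,\Psi(Ms_n)\ll R^{k-\theta+2\varepsilon},$$
*uniformly as long as the derivatives of $F$ and $w$ of each order are bounded.*

**Proof.** Let $\psi(s)=\int g(h)e(hs)\,dh$, where $g$ is supported in $|h|\asymp H$, $1\ll H\ll R^\theta$, and $g^{(j)}\ll H^{-1-j}$. We shall show that
$$\sum_nw(n/R)\,\psi(RF(n/R))\ll R^{k-\theta+\varepsilon}.\tag{5.3}$$
This suffices, for the following reason. Apply (5.3) to the dyadic parts of a band-limited Schwartz majorant, treating the frequencies $|h|\le1$ trivially. It follows that any interval of length $R^{-\theta}$ contains $O(R^{k-\theta+\varepsilon})$ of the values $RF(n/R)$. As $\Psi$ has bounded variation, we may then replace $s_n$ by $RF(n/R)$, and the case $M\ge R^\theta$ follows. For smaller $M$, the function $\Psi(Ms)-\Psi(R^\theta s)$ is a sum of $O(\log R)$ functions $\psi$.

By Poisson's formula and stationary phase in the $k+2$ variables $n,h$, the sum (5.3) is $O((RH)^{k/2})$. This settles $k=1$, and also $k=6$ when $H\le R^{2/3}$. In the remaining case put
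$$\tau=H/R,\qquad X=(\tau^2R)^{1/4},\qquad Y=X/\tau,$$
so that $Y^2/R=X^{-2}$, $HX^{-2}=\sqrt R$ and $HY^3/R^2=1/X$.

After a partition of unity we may assume that $F(x',x_7)=a(x',x_7)(x_7-f(x'))$, with $|a|\asymp1$ and $\nabla f$ a diffeomorphism. We average over smooth cut-offs to $|n'-x|\le Y$, with the measure $Y^{-6}dx$. Write
$$p=\nabla f(x/R),\qquad Q(p)=f''(x/R),$$
$$n'=x+Y\xi,\qquad n_7=Rf(x/R)+Yp\cdot\xi+X^{-2}\zeta.$$
By the decay of $\psi$, a smooth cut-off to $\zeta\ll1$ can be inserted with negligible error. By Taylor's formula, $hRF(n/R)$ is the sum of three terms:

- an affine function of $n$;
- the quadratic form $-\frac t2\,n'\cdot Qn'$, where $t=h\,a(x/R,f(x/R))/R$;
- a function of $(\xi,\zeta)$ with bounded derivatives.

We absorb the last term into the weight. Now square the sum over $n$, and apply Poisson's formula for each difference $(u,u_0)$. By Lemma 3(A), the square is
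$$\ll Y^6X^{-2}\sum_{v\in\Gamma_X(p,t)}(1+|v|)^{-20}\ll Y^6X^{-2}\alpha(\Gamma_X(p,t)).$$
Integration over $x$ and $h$ by means of Lemma 5 bounds (5.3) by
$$O(R^{6+\varepsilon}Y^{-3}X^{-1})=O(\tau R^{5+\varepsilon}).\qquad∎$$

**Corollary.** *Let $\Gamma$ be a translate of a lattice with covering radius $O(1/R)$ in a Euclidean space of fixed dimension, and let $0<\mu\le1$. Let $W$ have compact support and $j$-th derivatives $O(\mu^{-j})$, $j\ge0$. On the $\mu$-neighbourhood $\mathcal V$ of the support, let $F$ have bounded derivatives of each positive order, with $|\nabla F|\gg1$. Suppose that at each point of the support, the Hessian of $F$ restricted to some $k$-dimensional subspace of $(\nabla F)^\perp$ has all eigenvalues $\gg\mu$ in modulus. If $M\gg1$ and $s_y=RF(y)+O(R^{-1+\varepsilon})$, then*
$$\sum_{y\in\Gamma}W(y)\Psi(Ms_y)\ll(\mu^3R)^{-1-\theta}R^{2\varepsilon}\,\#(\Gamma\cap\mathcal V).$$

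**Proof.** Put $S=c^2\mu^3$ and $R'=cSR$. We may assume $R'\ge2$. Split $W$ smoothly into pieces of diameter $c\mu$. At one point of a piece, choose orthogonal eigenvectors $v_1,\dots,v_k$ of the restricted Hessian on which it takes the values $\pm S$. Then $|v_i|\ll c\mu$. Subdivide the piece smoothly into cells with edges $v_1,\dots,v_k$ and width $c^2\mu^2$ in the orthogonal directions.

At the centre of a cell, correct each $v_i$ by $O(c^2\mu^2)$ to make it orthogonal to $\nabla F$, and put $v_{k+1}=S\nabla F/|\nabla F|^2$. Choose lattice vectors $b_i$ with $R'b_i=v_i+O(cS)$. For $y$ in a bounded dilate of the cell, Taylor's formula gives, on bounded sets,
$$S^{-1}F\Big(y+R'\sum x_ib_i\Big)=\text{const}+x_{k+1}+\frac12\sum_{i\le k}\pm(x_i-x_i^0)^2+O(c)$$
in the $C^2$ norm, with $x_i^0\ll1$. The higher derivatives in $x$ are bounded, and so are those of the weight.

Average the sum over the translations $y\mapsto y+\sum m_ib_i$, with a smooth weight on $|m|\le R'$, and apply Theorem 2 to the sum over $m$. This gains a factor $R'^{-1-\theta+2\varepsilon}$ for each $y$. The dilated cells lie in $\mathcal V$ and have bounded overlap. ∎

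## 6. Estimation of the sum over the spectrum

We return to (2.1), where only the terms with $|\lambda_n-\lambda|\le\lambda^{\varepsilon/2}$ matter. For $n_d\ll\lambda$, the points $y(n,\sigma)$ are $\gg1/\lambda$ apart. By Proposition 3(A), for any set $\mathcal X$ of root vectors and small $t$,
$$\operatorname{vol}K\{\gamma\in\mathcal X,\ |\Lambda-1|\le t\}\ll t\,\nu(\mathcal X).\tag{6.1}$$
Note also that a perturbation of norm $c\rho$ changes $r$ by a bounded factor only.

Let $\lambda^{-1+\varepsilon}\le t\le1$, and consider the relevant $n$ with $r(P_n)\ll t$. By Proposition 2(B), all $P$ with $|K(P)-K(P_n)|\le1/\lambda$ satisfy $r\ll t$ and $\Lambda-1\ll\lambda^{-1+\varepsilon/2}$. By (3.3), these balls have overlap $O(\log^d\lambda)$. Hence (6.1) and Lemma 4 show that the number of such $n$ is
$$\ll\lambda^{d-1+\varepsilon}\,\nu\{r\ll t\}\ll\lambda^{d-1+\varepsilon}t^{1-\varepsilon}.\tag{6.2}$$
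The same bound holds for those with $b-\gamma_{d-1}\ll t$.

We divide the regular polynomials into *classes* by smooth dyadic partitions of unity in all the differences $\gamma_i-\gamma_l$ and $\gamma_i-a_l$, $l\le d$. On a class, the chamber is fixed, and so are the orders of magnitude of $\delta_i$, $\rho$ and $r$.

*Case 1: $d\ge55$.* By (6.2), the non-regular $P_n$ and the classes with $r\le\lambda^{-1+\varepsilon}$ contribute $O(\lambda^{d-2+3\varepsilon})$. Take one of the other classes, and let $\mathcal X$ be a slight enlargement of it. Let $W$ be its weight, multiplied by a smooth cut-off to $|\Lambda-1|\le cr$. Choose $\eta$ as in Lemma 4, and a set $\mathcal G$ of eight indices with $\delta_i\gg\eta$. Put $R=\lambda r$ and $P_n^*=K^{-1}(y(n,\sigma))$.

If $W(P_n)$ or $W(P_n^*)$ is nonzero, then (3.3) and Proposition 2(B) place both polynomials in the enlarged class. So (3.4) applies and gives
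$$\|P_n-P_n^*\|\ll(\lambda R)^{-1}\log\lambda.$$
Consequently, with $F=(\Lambda\circ K^{-1}-1)/r$,
$$\lambda_n-\lambda=RF(y(n,\sigma))+O(R^{-1+\varepsilon}),\qquad W(P_n)=W(P_n^*)+O(R^{-2+\varepsilon}).\tag{6.3}$$
By (6.1), the number of points involved is
$$\ll\lambda^dr\,\nu(\mathcal X).\tag{6.4}$$

Write $P=\Pi\cdot\prod_{i\in\mathcal G}(u-\gamma_i)$. Subdivide $W$ smoothly, localizing the $\gamma_i$ with $i\in\mathcal G$ at scale $c\eta\sqrt r$, and the coefficients of $\Pi$ at scale $cr$. Let $P,P_0$ belong to the same piece. By Proposition 3(A), Cauchy's estimates and (4.4),
$$\eta\sqrt r\,\|Z_P-Z_{P_0}\|\ll r+Tr^{3/2}\ll r.$$
Hence the Euclidean norms
$$\|y\|_P^2=\min\Big\{\frac{|\zeta|^2}{\eta^2r}+\frac{|v|^2}{r^2}:\ y=Z_P\zeta+v\Big\}$$
are uniformly equivalent on the piece.

We fix $n_d$ and apply the Corollary on the corresponding hyperplane, with the norm $\|\cdot\|_{P_0}$, $k=6$, $M=1$ and $\mu=c\eta^3$. The conditions $n_j\ge0$, $j<d$, are automatic, since $I_j\gg r$ on the piece by Proposition 3(B). It remains to check the hypotheses.

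The lattice $\lambda^{-1}\mathbb Z^{d-1}$ has covering radius $O(1/R)$. By Proposition 3(B), $F$ is bounded and holomorphic on a ball of fixed radius about each point of the piece, so its derivatives are bounded. Further, $|\nabla F|\gg1$ because $\omega_1\gg1$.

At most three roots can be close together, so $|P'(\gamma_i)|\gg\eta^2$ for $i\in\mathcal G$. The correction $g$ in Proposition 3(B) therefore changes these roots, and hence $\Pi$, by $O(r\eta^{-2})$. Thus the $j$-th derivatives of the weight are $O(\eta^{-3j})$.

Finally, split $\mathbb R^{\mathcal G}$ into two coordinate subspaces according to the sign of $h_i$. In each of them, require the last coordinate of $Z_P\zeta$ to vanish. At least six dimensions remain. The corresponding vectors $Z_P\zeta$ lie in our hyperplane and are tangent to the level set of $F$. By Proposition 2(A), the Hessian of $F$ on their span has eigenvalues of modulus $\gg\eta^2\min_{\mathcal G}|h_i|\gg\eta^3$.

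The neighbourhoods $\mathcal V$ of the pieces have bounded overlap. Summing over the pieces and over $n_d$, and using (6.3) and (6.4), we find that the class contributes
$$\ll\eta^{-18}R^{-2+2\varepsilon}\lambda^dr\,\nu(\mathcal X)\ll\lambda^{d-2+2\varepsilon}\int_{\mathcal X}\eta^{-18}r^{-1+2\varepsilon}\,d\nu.$$
By Lemma 4, the sum over all classes is $O(\lambda^{d-2+2\varepsilon})$.

*Case 2: $d\ge2$ arbitrary.* Put $\beta=1/83$, and refine the classes dyadically in $b-\gamma_{d-1}$. By (6.2), we may assume $r\gg\lambda^{-\beta}$ and $b-\gamma_{d-1}\gg\lambda^{-\beta}$, at a cost of $O(\lambda^{d-1-\beta+2\varepsilon})$. Then $\omega_d\ll\lambda^{\beta/2}$ and $n_d\gg\lambda^{1-3\beta/2}$. Replacing $t_{n_d}$ by $n_d+\frac34$ in the definition of $P_n^*$, we get
$$\|P_n-P_n^*\|\ll\lambda^{-2+2\beta}\log\lambda,$$
and the points $I(P_n^*)$ now lie on a translate of $\lambda^{-1}\mathbb Z^d$.

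We use the coordinates $\lambda^{2\beta}I$ and a smooth cut-off to $\Lambda\asymp1$, with
$$R=\lambda^{1-2\beta},\qquad M\asymp\omega_d,\qquad F=\lambda^{2\beta}(\Lambda-1)/M,$$
where $M$ is constant on the class. By Propositions 2 and 3, the weight and $F$ have bounded derivatives, and $|\nabla F|\asymp1$. Also $\partial I/\partial\gamma_1\ll\lambda^\beta$ and $|h_1|\gg\lambda^{-\beta}$. So the Hessian of $F$ in this tangent direction has modulus $\gg\lambda^{-6\beta}$.

The Corollary, with $k=1$ and $\mu=\lambda^{-6\beta}$, bounds the contribution of each class by
$$O\big(\lambda^{d+2\varepsilon-\frac43(1-20\beta)}\big)=O(\lambda^{d-1-\beta+2\varepsilon}).$$
The number of classes is at most a power of $\log\lambda$. Summing over the parity classes and applying Lemma 1, we obtain both upper bounds of Theorem 1. ∎
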